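\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ot}{\widetilde{\mathcal O}}

\title{Random minibatch cuts learn a convex constraint set:\\ near-optimal rounding from a nearly linear number of subgradients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how much of a convex set in $\R^n$, defined by possibly infinitely many functional constraints, can be learned from random observations of those constraints. We propose a cutting-plane algorithm that tests a minibatch of constraints at a Gaussian perturbation of its current center. Using $\Ot(n)$ subgradients and $\Ot(n/\delta)$ sampled constraints, it finds an ellipsoid that satisfies all but a fraction $\delta$ of the constraints and whose dilation by $\Ot(n)$ contains the whole feasible set. No smoothness or linear regularity is assumed. In particular, a convex body can be rounded to the ratio of John's theorem, up to logarithmic factors, with $\Ot(n)$ calls to a separation oracle. The earlier bounds known to us give ratio $\mathcal O(n^{3/2})$ with $\Ot(n^2)$ calls, or ratio $\mathcal O(n)$ with $\Ot(n^{3.5})$ calls. We show that the ratio, the number of separation calls and the number of samples are all optimal up to logarithmic factors. The proof uses a randomly perturbed L\"owner ellipsoid, whose potential drops by a constant after every cut. Our bounds count oracle calls; the computation between calls is not claimed to be polynomial.
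\end{abstract}

\section{Introduction}

In robust control, statistical learning and semi-infinite programming, the feasible set is often the intersection of too many constraints to list, and an algorithm sees it only through samples. Random feasibility methods \cite{Pol01,Ned11,NN19} are designed for this situation. Nedi\'c and Necoara \cite{NN19} view their minibatch algorithms as learning the constraint set while optimizing over it. What those algorithms produce, however, is one nearly feasible point. Their speed is governed by a linear regularity constant, which depends on the coordinates, can be arbitrarily large, and for infinite families need not exist.

This raises a basic question: how many random observations are needed to learn the set itself, well enough to choose good coordinates for it? The classical way to make this precise is rounding. An ellipsoid $\mathcal E$ with center $z$ is a \emph{$\kappa$-rounding} of $X$ if
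\[
\mathcal E\subseteq X\subseteq z+\kappa(\mathcal E-z).
\]
Every convex body in $\R^n$ has an $n$-rounding \cite{Joh48}, and a simplex has no better one. On the other hand, finding even one point of a body takes $\Omega(n)$ separation calls. We show that these two limits can be met simultaneously, up to logarithms. Thus rounding a convex set takes hardly more observations than finding a point in it.

\medskip\noindent\textit{Contributions}.
Suppose the feasible set lies in a known ball of radius $R$ and contains an unknown ball of radius $r$, and let $L=\ln(10^6nR/r)$. Our algorithm makes $\mathcal O(nL^2)$ cuts and uses minibatches of $\lceil1/\delta\rceil$ constraints. It returns an ellipsoid that lies inside all but a fraction $\delta$ of the constraint sets, and whose dilation by $\mathcal O(nL^{5/2})$ contains the feasible set (Theorem~\ref{thm:main}). For one body given by a separation oracle, this is an $\Ot(n)$-rounding from $\Ot(n)$ calls (Corollary~\ref{cor:body}). Theorem~\ref{thm:lower} gives matching lower bounds up to logarithms; in particular, polynomially many calls cannot give a ratio $o(n/\log n)$ even for symmetric bodies. As a consequence, every system of $m$ constraints with a bounded, full-dimensional feasible set can be put, after $\Ot(n)$ cuts, in a form where the regularity constant of \cite{NN19} is $\Ot(mn^2)$ (Corollary~\ref{cor:reg}).

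The difficulty is the following. A convex set that contains most of a Gaussian distribution contains the ellipsoid of half a standard deviation, so Gaussian test points can certify an inner ellipsoid. But the test points lie $\sqrt n$ times farther out than the ellipsoid they certify. Shallow-cut methods make progress only from cuts that meet a small ellipsoid, whose dilation by about $n$ covers the current localization set. Combining the two loses $n\cdot\sqrt n$. Our method makes progress from every cut that meets a certain \emph{zonoid}. This zonoid contains most of a Gaussian whose standard deviation is $1/\Ot(n)$ times the radius of a covering ellipsoid, which recovers the factor $\sqrt n$.

\medskip\noindent\textit{Related works}.
Random subgradient steps for convex inequalities were introduced by Polyak \cite{Pol01}, combined with an objective in \cite{Ned11}, and extended to minibatches in \cite{NN19}. Recent variants adapt the stepsize \cite{CN26} or the sampling \cite{MDBE26}. Cutting-plane methods for sampled constraints appear in \cite{KDV03,Ois07,CD07}, and our stopping test is the standard one from that literature. These methods, like the scenario approach \cite{CC06}, return a point that violates few constraints. With exact separation, a feasible point can be found with $\mathcal O(nL)$ calls \cite{Vai96,BV04}.

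The closest earlier work concerns rounding. The shallow-cut ellipsoid method gives ratio $\mathcal O(n^{3/2})$ with $\mathcal O(n^3L)$ separation calls \cite{GLS88}. Anstreicher \cite{Ans99} obtained the same ratio with $\mathcal O(n^2L)$ calls, using the volumetric barrier. Ratio $\mathcal O(n)$ follows from putting the body in near-isotropic position by random walks \cite{KLS97,LV06}; the best bound we know is $\Ot(n^{3.5})$ membership calls, given an interior ball \cite{JLLV}. All of these run in polynomial time, and ours is not known to. The isotropic methods also give more than a rounding, and use a weaker oracle.

Our potential combines the L\"owner ellipsoid with the random linear perturbation of follow-the-perturbed-leader algorithms \cite{Han57,KV05}. We bound the growth of the perturbation by the usual determinant argument of online learning (see, e.g., \cite{HAK07}). The hidden slab and spike in Theorem~\ref{thm:lower}(a) follow the lower bounds for radii in \cite{LS92,BGK01}.

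\medskip\noindent\textit{Notation}.
We write $\|\cdot\|$ for the Euclidean norm, $\mathbb B$ for its closed unit ball, and $\|x\|_A^2=\la x,Ax\ra$ for $A\succ0$. The Gaussian law with mean $x$ and covariance $Q$ is $\mathcal N(x,Q)$, and $t^+=\max\{t,0\}$. The symbol $\Ot$ hides factors polynomial in $L$ and in the logarithm of the inverse failure probability.

\medskip\noindent\textit{Outline}.
Section~\ref{sec:problem} states the problem. Section~\ref{sec:alg} presents and analyzes the algorithm, Section~\ref{sec:lower} proves the lower bounds, and Section~\ref{sec:ext} discusses consequences and limitations.

\subsection{Problem formulation}\label{sec:problem}

The set to be learned is
\[
X=\bigcap_{\omega\in\mathcal A}X_\omega,\qquad X_\omega=\{x\in Y\mid g_\omega(x)\le0\}.
\]
Here $\mathcal A$ is an arbitrary index set with a probability distribution $\mathbf P$, the set $Y$ is closed, convex and easy to project on, and each $g_\omega:\R^n\to\R$ is convex. We assume that $(\omega,x)\mapsto g_\omega(x)$ is measurable.

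\begin{assumption}\label{as:main}
For known numbers $0<r\le R$, we have $X\subseteq R\mathbb B$, and $X$ contains a ball of radius $r$ whose center is unknown.
\end{assumption}

We use the constraints only through \emph{cuts}. If $y\notin X_\omega$, then one subgradient of $g_\omega$, or one projection on $Y$, provides a vector $a\ne0$ such that
\begin{equation}\label{eq:cut}
\la a,x-y\ra\le0\qquad\text{for all }x\in X_\omega.
\end{equation}
Any other separation oracle for $X_\omega$ would do equally well. After rescaling we take $R=1$, so $r\le1$.

\section{Random minibatch cutting-plane algorithm}\label{sec:alg}

We fix the parameters
\[
L=\ln(10^6n/r),\qquad \lambda=\frac1{8L},\qquad \rho^2=40nL^2.
\]
Since $L>13$, we have $L^3\le e^L$ and $\lambda\le1/100$. Since also $n\le10^{-6}e^L$,
\begin{equation}\label{eq:small}
\rho^2e^{-2L}\le1/100.
\end{equation}

The \emph{state} of the algorithm is a compact convex set $P\supseteq X$ together with a matrix $Q\succ0$. Let $G\sim\mathcal N(0,Q)$, and define the potential
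\begin{equation}\label{eq:potential}
\Phi(P,Q)=\min_{A\succ0,\;z\in\R^n}\Big\{-\ln\det A+\E\max_{v\in P}\big[\la G,v\ra+\|v-z\|_A^2\big]\Big\}.
\end{equation}
Without $G$, this problem would define the smallest ellipsoid containing $P$. That ellipsoid can ignore a cut, because its contact points can move elsewhere. The perturbation makes them costly to move.

Given a state, fix a minimizer $(A,z)$ of \eqref{eq:potential} and put
\[
h(\theta)=\max_{v\in P}\big[\la\theta,v\ra+\|v-z\|_A^2\big].
\]
The function $h$ is convex, and every maximizer is a subgradient of $h$. Hence the maximizer $v(\theta)$ is unique for almost every $\theta$. We define the \emph{spread} of a direction $a$, the \emph{tolerance set}, and the \emph{test covariance} by
\[
s(a)=\E\,|\la a,v(G)-z\ra|,\qquad
W=\{w\mid|\la a,w\ra|\le s(a)/4\ \text{ for all }a\},\qquad
\Sigma=\frac{A^{-1}}{144\rho^2L}.
\]
The set $W$ is the zonoid mentioned in the introduction.

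\begin{center}
\fbox{\parbox{0.93\textwidth}{
\begin{center}\textbf{Algorithm}\end{center}
Given $\delta,\zeta\in(0,1)$, set $N=\lceil1/\delta\rceil$ and $S=\lceil13\ln(501nL^2/\zeta)\rceil$. Start from $P=\mathbb B$, $Q=I$ and $j=0$. The objects $A,z,s,W,\Sigma$ are recomputed whenever $P$ or $Q$ changes. Repeat:
\begin{enumerate}
\item \emph{Refine.} While some $a$ satisfies $\|a\|_{Q^{-1}}^2=\lambda$ and $s(a)<1$, replace $Q$ by $Q+aa^T$.
\item \emph{Observe.} Draw $w$ from $\mathcal N(0,\Sigma)$ conditioned on $W$, and set $y=z+w$. Independently draw $\omega_1,\dots,\omega_N\sim\mathbf P$, and check whether $y\in X_{\omega_i}$ for each $i$.
\item \emph{Cut.} If some check fails, take one corresponding vector $a$ as in \eqref{eq:cut}, replace $P$ by $P\cap\{u\mid\la a,u-y\ra\le0\}$, and set $j=0$. Otherwise increase $j$ by one.
\item If $j=S$, return $P$ and the ellipsoid $\mathcal E=z+\frac12\Sigma^{1/2}\mathbb B$.
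\end{enumerate}}}
\end{center}

Step 1 makes no oracle calls. In Step 2 all $N$ constraints are evaluated at the same point, so they can be assigned to separate cores, as in the parallel method of \cite{NN19}. By \eqref{eq:cut}, the inclusion $X\subseteq P$ is preserved.

\subsection{Preliminary results}

We call a state \emph{admissible} if $\Phi(P,Q)\le37nL^2$. Lemma~\ref{lem:count} will show that the algorithm visits only admissible states. We begin with the optimality conditions for \eqref{eq:potential}.

\begin{lemma}\label{lem:opt}
Let Assumption~\ref{as:main} hold. The minimum in \eqref{eq:potential} is attained, $\Phi(P,Q)\ge-2nL$, and
\begin{equation}\label{eq:moments}
\E\,v(G)=z,\qquad \E\,(v(G)-z)(v(G)-z)^T=A^{-1}.
\end{equation}
If the state is admissible, then
\begin{align}
\|u-z\|_A&\le\rho&&\text{for all }u\in P,\label{eq:cover}\\
r\|a\|\le\max_{u\in P}|\la a,u-z\ra|&\le\rho^2s(a)&&\text{for all }a\in\R^n.\label{eq:spread}
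\end{align}
\end{lemma}

\begin{proof}
Let $J(A,z)$ be the objective in \eqref{eq:potential}, and let $\mu$ be the largest eigenvalue of $A$. We have $\E\la G,u\ra=0$ for each fixed $u$, and $P$ contains a ball of radius $r$. Therefore
\begin{equation}\label{eq:Jlower}
J(A,z)\ \ge\ -\ln\det A+\max_{u\in P}\|u-z\|_A^2\ \ge\ r^2\mu-n\ln\mu.
\end{equation}
On a sublevel set of $J$, these inequalities bound first $\mu$ from above, then the smallest eigenvalue of $A$ from below, and then $\|z\|$. As $J$ is continuous, its minimum is attained. Minimizing the last expression in \eqref{eq:Jlower} over $\mu$ gives $\Phi\ge n-n\ln(n/r^2)\ge-2nL$.

At a minimizer, $v(G)$ is almost surely unique. By Danskin's theorem and dominated convergence, the derivatives of $J$ in $z$ and in $A$ are
\[
-2A\,\E(v(G)-z)\qquad\text{and}\qquad-A^{-1}+\E(v(G)-z)(v(G)-z)^T.
\]
Both vanish, which gives \eqref{eq:moments}.

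Now let the state be admissible. The function $r^2\mu-n\ln\mu$ is increasing for $\mu\ge n/r^2$, and $n/r^2\le e^{2L}$. At $\mu=e^{3L}$ it equals $10^{12}n^2e^L-3nL$, which exceeds $37nL^2$. Hence $\mu\le e^{3L}$ and $\ln\det A\le3nL$. The first inequality in \eqref{eq:Jlower} then yields $\|u-z\|_A^2\le37nL^2+3nL\le\rho^2$, which is \eqref{eq:cover}.

By \eqref{eq:cover}, $|\la a,u-z\ra|\le\rho\|a\|_{A^{-1}}$ for $u\in P$. Together with \eqref{eq:moments}, this gives
\[
\|a\|_{A^{-1}}^2=\E\la a,v(G)-z\ra^2\le\rho\|a\|_{A^{-1}}\,s(a).
\]
So $\|a\|_{A^{-1}}\le\rho s(a)$, and the upper bound in \eqref{eq:spread} follows. The lower bound holds because $P$ contains a ball of radius $r$.
\end{proof}

The next lemma shows that the tolerance set contains most of the test Gaussian. This is where the factor $\sqrt n$ is gained.

\begin{lemma}\label{lem:gauss}
In an admissible state, $\mathcal N(0,\Sigma)(W)\ge15/16$.
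\end{lemma}

\begin{proof}
Let $Z\sim\mathcal N(0,A^{-1})$ be independent of $v=v(G)$, and put $\varphi=\la v-z,AZ\ra$. Write $\E_v$ for expectation over $v$ alone. By \eqref{eq:moments},
\begin{equation}\label{eq:repr}
Z=\E_v[\varphi\,(v-z)].
\end{equation}
Given $v$, the variable $\varphi$ is a centered Gaussian with standard deviation $\|v-z\|_A\le\rho$. Let $t=2\sqrt L$ and
\[
D(Z)=\E_v\big[|\varphi|\,\mathbf 1\{|\varphi|>t\rho\}\big].
\]
Then $\E D(Z)\le\rho e^{-t^2/2}=\rho e^{-2L}$. By Markov's inequality, $D(Z)\le16\rho e^{-2L}$ with probability at least $15/16$. On this event, \eqref{eq:repr}, \eqref{eq:spread} and \eqref{eq:small} give, for all $a$ simultaneously,
\[
|\la a,Z\ra|\le t\rho\,s(a)+\rho^2s(a)D(Z)\le(t+1)\rho\,s(a)\le3\sqrt L\,\rho\,s(a).
\]
Thus $Z/(12\rho\sqrt L)\in W$ on this event, and this vector has law $\mathcal N(0,\Sigma)$.
\end{proof}

We now bound the effect of the two kinds of update. In both proofs $a$ satisfies $\|a\|_{Q^{-1}}^2=\lambda$, and we write
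\[
\xi(\theta)=\la a,Q^{-1}\theta\ra/\sqrt\lambda,
\]
so that $\xi(G)$ is a standard Gaussian.

\begin{lemma}[cuts]\label{lem:cut}
Let $(P,Q)$ be admissible, let $\|a\|_{Q^{-1}}^2=\lambda$, and let $P'$ be a compact convex set with
\[
X\subseteq P'\subseteq\{u\in P\mid\la a,u-z\ra\le s(a)/4\}.
\]
Then $\Phi(P',Q)\le\Phi(P,Q)-s(a)/13$.
\end{lemma}

\begin{proof}
Write $s=s(a)$. Let $h'$ be defined like $h$, with the same $(A,z)$, but with the maximum taken over $P'$. Then
\[
\Phi(P,Q)-\Phi(P',Q)\ge\E[h(G)-h'(G)].
\]
Splitting $\la\theta,u\ra=\la\theta-a,u\ra+\la a,u\ra$, we obtain
\[
h'(\theta)\le h(\theta-a)+\la a,z\ra+s/4,\qquad
h(\theta)\ge h(\theta-a)+\la a,v(\theta-a)\ra.
\]
Also $h'\le h$. Consequently,
\[
h(\theta)-h'(\theta)\ge\psi(\theta-a),\qquad\text{where }\ \psi(\theta)=\big(\la a,v(\theta)-z\ra-s/4\big)^+.
\]
By \eqref{eq:moments}, the variable $\la a,v(G)-z\ra$ has mean zero, so its positive part has mean $s/2$. Hence $\E\psi(G)\ge s/4$. Moreover $0\le\psi\le\rho^2s$ by \eqref{eq:spread}.

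The density of $G-a$ relative to that of $G$ is $\exp(-\sqrt\lambda\,\xi-\lambda/2)$. This is at least $1/3$ wherever $\xi\le\lambda^{-1/2}$. The event $\xi(G)>\lambda^{-1/2}$ has probability at most $e^{-1/(2\lambda)}=e^{-4L}$. Using \eqref{eq:small}, we conclude that
\[
\E\psi(G-a)\ge\frac13\Big(\frac s4-\rho^2s\,e^{-4L}\Big)\ge\frac s{13}.\qedhere
\]
\end{proof}

\begin{lemma}[refinements]\label{lem:refine}
Let $(P,Q)$ be admissible and let $\|a\|_{Q^{-1}}^2=\lambda$. Then
\[
\Phi(P,Q+aa^T)\le\Phi(P,Q)+s(a).
\]
\end{lemma}

\begin{proof}
Write $s=s(a)$. Put $\eta=(\sqrt{1+\lambda}-1)/\sqrt\lambda\le\sqrt\lambda/2$ and $G'=G+\eta\,\xi(G)\,a$. Since $\E[\xi(G)G]=a/\sqrt\lambda$, a direct computation gives
\[
G'\sim\mathcal N(0,Q+aa^T),\qquad\xi(G')=\sqrt{1+\lambda}\,\xi(G).
\]
Keeping $(A,z)$ fixed, we see that the increase of $\Phi$ is at most $\E[h(G')-h(G)]$. By convexity, $h(G')-h(G)\le\la v(G'),G'-G\ra$. As $\E\xi(G)=0$, it follows that
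\begin{equation}\label{eq:reward}
\E[h(G')-h(G)]\le\eta\,\E\big[\xi(G)\la a,v(G')-z\ra\big]
\le\frac{\sqrt\lambda}2\,\E\big[|\xi(G')|\,|\la a,v(G')-z\ra|\big].
\end{equation}
The density of $G'$ relative to that of $G$ is
\[
(1+\lambda)^{-1/2}\exp\Big(\frac{\lambda\xi^2}{2(1+\lambda)}\Big),
\]
which is at most $\sqrt e$ wherever $|\xi|\le\lambda^{-1/2}$. So the event $|\xi(G')|\le\lambda^{-1/2}$ contributes at most $\frac{\sqrt e}2s$ to the right side of \eqref{eq:reward}. On the complementary event we use \eqref{eq:spread} and
\[
\E\big[|\xi(G')|\,\mathbf 1\{|\xi(G')|>\lambda^{-1/2}\}\big]
=\sqrt{2(1+\lambda)/\pi}\;e^{-1/(2\lambda(1+\lambda))}\le e^{-2L}.
\]
By \eqref{eq:small}, its contribution is at most $s/100$. Finally, $\sqrt e/2+1/100<1$.
\end{proof}

\subsection{Convergence rates}

Cuts lower the potential, while refinements may raise it. Refinements are limited by the determinant of $Q$, and this in turn limits the number of cuts. The next bound holds for every realization of the samples and every choice of cuts.

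\begin{lemma}\label{lem:count}
Let Assumption~\ref{as:main} hold. Every state visited by the algorithm is admissible. The algorithm performs at most $36nL^2$ refinements and at most $500nL^2$ cuts.
\end{lemma}

\begin{proof}
Taking $A=I$ and $z=0$ in \eqref{eq:potential} shows that the initial potential is at most $\sqrt n+1\le nL^2$. Let $T_1$ and $T_2$ be the numbers of cuts and of refinements made so far. We prove by induction on the updates that
\begin{equation}\label{eq:invariant}
T_2\le36nL^2,\qquad\Phi(P,Q)\le nL^2+T_2-T_1/13.
\end{equation}
Note that \eqref{eq:invariant} implies admissibility.

Suppose the next update is a cut. Rescale its normal so that $\|a\|_{Q^{-1}}^2=\lambda$. Step 1 has terminated, so $s(a)\ge1$. Since $y-z\in W$, every remaining point $u$ satisfies $\la a,u-z\ra\le\la a,y-z\ra\le s(a)/4$. By Lemma~\ref{lem:cut}, the potential drops by at least $1/13$.

Suppose instead that the next update is a refinement. By Lemma~\ref{lem:refine}, the potential rises by less than $1$. It remains to bound the new value of $T_2$, which is at most $36nL^2+1\le\rho^2$. Each refinement so far multiplied $\det Q$ by $1+\lambda$. Each used a vector with $s(a)<1$ in an admissible state, so that $\|a\|\le\rho^2/r$ by \eqref{eq:spread}. The inequality between the arithmetic and geometric means gives
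\[
(1+\lambda)^{T_2}=\det Q\le\Big(\frac{\operatorname{tr}Q}n\Big)^n\le\Big(1+\frac{\rho^6}{nr^2}\Big)^n\le e^{4nL}.
\]
In the last step we used $\rho^6/(nr^2)=64000\,(n/r)^2L^6$, $\ n/r=10^{-6}e^L$ and $L^6\le e^{2L}$. Since $\ln(1+\lambda)\ge1/(9L)$, we obtain $T_2\le36nL^2$. This proves \eqref{eq:invariant}.

Finally, $\Phi\ge-2nL$ by Lemma~\ref{lem:opt}. Hence $T_1\le13(37nL^2+2nL)\le500nL^2$.
\end{proof}

We can now state the main result.

\begin{theorem}\label{thm:main}
Let Assumption~\ref{as:main} hold, and put $L=\ln(10^6nR/r)$ and $\kappa=960\,nL^{5/2}$. The algorithm always stops. It makes at most $500nL^2$ cuts and samples
\[
\mathcal O\Big(\frac{nL^2}\delta\ln\frac{nL}\zeta\Big)
\]
constraints. Its output always satisfies
\begin{equation}\label{eq:outer}
X\subseteq P\subseteq z+\kappa(\mathcal E-z),
\end{equation}
and with probability at least $1-\zeta$ it also satisfies
\begin{equation}\label{eq:inner}
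\mathbf P\{\omega\mid\mathcal E\subseteq X_\omega\}\ge1-\delta.
\end{equation}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:count}, Step 2 is executed in at most $501nL^2$ different states. It is executed at most $S$ times in each of them, with $N$ samples each time. This gives the stated counts.

By \eqref{eq:cover} and the definition of $\Sigma$,
\[
P-z\subseteq\rho A^{-1/2}\mathbb B=12\rho^2\sqrt L\;\Sigma^{1/2}\mathbb B=24\rho^2\sqrt L\,(\mathcal E-z).
\]
Since $24\rho^2\sqrt L=\kappa$, this is \eqref{eq:outer}.

To prove \eqref{eq:inner}, let $\nu$ be the law of the test point $y$ in a given state. Call an index $\omega$ \emph{bad} if $\nu(X_\omega)<7/8$. Call the state \emph{bad} if its bad indices have probability greater than $\delta$. In a bad state, a minibatch contains a bad index with probability at least $1-(1-\delta)^N\ge1-1/e$. The point $y$ is independent of the minibatch, so it violates the first such constraint with conditional probability at least $1/8$. Each iteration in a bad state therefore makes a cut with probability at least $(1-1/e)/8\ge1/13$. Given the past, the algorithm stops in that state with probability at most $e^{-S/13}$. Summing over the states, it stops in a bad state with probability at most $\zeta$.

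It remains to show that $\mathcal E\subseteq X_\omega$ whenever $\omega$ is not bad. By Lemma~\ref{lem:gauss},
\begin{equation}\label{eq:mass}
\mathcal N(z,\Sigma)(X_\omega)\ge\frac78\cdot\frac{15}{16}>0.8.
\end{equation}
If a point of $\mathcal E$ were outside the closed convex set $X_\omega$, some halfspace would contain $X_\omega$ and miss that point. Such a halfspace extends less than half a standard deviation beyond $z$. Its Gaussian measure is therefore below $0.7$, which contradicts \eqref{eq:mass}.
\end{proof}

The conclusion \eqref{eq:inner} is uniform over the ellipsoid: the same set of constraints, of probability at least $1-\delta$, holds at all of its points. For a single body it gives a true rounding, and a second run almost removes the dependence of the ratio on $R/r$.

\begin{corollary}\label{cor:body}
Let a convex body $X$ satisfying Assumption~\ref{as:main} be given by a separation oracle. With $\mathcal O(nL^2\ln(nL/\zeta))$ calls, a randomized algorithm finds, with probability at least $1-\zeta$, an $\mathcal O(n\ln^{5/2}(nL))$-rounding of $X$.
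\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} with one index, $\delta=1/2$ and failure probability $\zeta/2$. Then \eqref{eq:inner} says that $\mathcal E\subseteq X$. In coordinates where $\mathcal E=\mathbb B$, Assumption~\ref{as:main} holds with $r=1$ and $R=\kappa$. Run the algorithm again in these coordinates, aborting if it exceeds the bounds of Lemma~\ref{lem:count}. Its new parameter is $\ln(10^6n\kappa)=\mathcal O(\ln(nL))$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

The simplex shows that the ratio cannot be smaller than $n$ in general. Part (a) below shows more: although symmetric bodies have $\sqrt n$-roundings, polynomially many calls cannot find them. Parts (b) and (c) show that our numbers of samples and of separation calls are needed even to find one point. All three parts allow randomized algorithms and unlimited computation.

\begin{theorem}\label{thm:lower}
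Let $n\ge20$.
\begin{enumerate}
\item[(a)] Suppose an algorithm makes at most $T\ge1$ value and subgradient calls to a single constraint function. Suppose that, for every origin-symmetric body $X$ with $n^{-1/2}\mathbb B\subseteq X\subseteq n^{1/2}\mathbb B$, it finds a $\kappa$-rounding with probability at least $9/10$. Then
\[
\kappa\ge\frac n{2\ln(40T)}.
\]
\item[(b)] Let $\delta\le1/8$. An algorithm that samples at most $n/(80\delta)$ constraints fails, on some instance with $R/r=4\sqrt n$, to find a point $x$ with $\mathbf P\{\omega\mid x\notin X_\omega\}\le\delta$ with probability greater than $1/2$. This holds even if each sampled constraint is revealed completely.
\item[(c)] An algorithm that makes at most $n/20$ calls to a separation oracle fails, on some body with $R/r=4\sqrt n$, to find a point of the body with probability greater than $1/2$.
\end{enumerate}
\end{theorem}

\begin{proof}
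(a) Put $\tau=\sqrt{2\ln(40T)/n}$. We may assume $\tau<1$, since otherwise the claim is trivial. Draw $\theta$ uniformly from the unit sphere, and consider
\[
X^-=\{x\in\mathbb B\mid|\la\theta,x\ra|\le\tau\},\qquad
X^+=\operatorname{conv}\big(\mathbb B\cup\{\pm\theta/\tau\}\big).
\]
Both are in the stated class. Describe each body by its gauge minus one. At a point $y\ne0$ with $|\la\theta,y\ra|\le\tau\|y\|$, both gauges equal $\|y\|$ and have $y/\|y\|$ as a subgradient. Let the oracles return this subgradient at such points, and $0$ at the origin.

Run the algorithm on $\mathbb B$, $X^-$ and $X^+$ with the same random seed. The queries of the first run are independent of $\theta$. By the standard bound on spherical caps, all of them satisfy $|\la\theta,y\ra|\le\tau\|y\|$ except with probability at most $2Te^{-n\tau^2/2}=1/20$. In that case the three runs coincide. So, with positive probability, one ellipsoid $z+H\mathbb B$ is a $\kappa$-rounding of both $X^-$ and $X^+$.

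The inclusion in $X^-$ gives $\|H^T\theta\|\le\tau$. The dilated ellipsoid contains both $\theta/\tau$ and $-\theta/\tau$, which gives $\|H^{-1}\theta\|\le\kappa\tau$. Hence
\[
1=\la H^T\theta,H^{-1}\theta\ra\le\kappa\tau^2.
\]

(b) Let $Y=[-1,1]^n$ and draw $\sigma\in\{-1,1\}^n$ uniformly. For each $i$, the constraint $\sigma_ix_i\ge1/2$ has probability $8\delta/n$. The remaining probability is given to a trivial constraint. The feasible set is a box containing a ball of radius $1/4$.

The expected number of nontrivial samples is at most $n/10$. So, with probability at least $4/5$, at least $n/2$ signs remain unseen. Given the observations, the output violates each unseen constraint independently with probability at least $1/2$. It must violate at most $n/8$ of them, which by Hoeffding's inequality has probability at most $e^{-n/16}$. The success probability is thus at most $1/5+e^{-n/16}<1/2$.

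(c) Take the same random box. For a query $y\in Y$, the oracle inspects $i=1,2,\dots$ and returns $-\sigma_ie_i$ for the first $i$ with $\sigma_iy_i<1/2$. A query outside $Y$ is answered by a facet of $Y$. Each sign not inspected before stops the scan with probability at least $1/2$. Hence a call inspects at most two new signs on average. With probability at least $4/5$, at least $n/2$ signs are never inspected. The success probability is at most $1/5+2^{-n/2}<1/2$.
\end{proof}

\section{Extensions}\label{sec:ext}

First, we return to the condition on which the rates of \cite{NN19} rest. It asks for a constant $c$ such that
\[
\dist^2(y,X)\le c\,\E\,(g_\omega^+(y))^2\qquad\text{for all }y\in Y.
\]
The constraints enter those rates through $cM_g^2$, where $M_g$ bounds their subgradients. For finite systems, Theorem~\ref{thm:main} replaces this problem-dependent quantity by a universal one.

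\begin{corollary}\label{cor:reg}
Let Assumption~\ref{as:main} hold for $m$ constraints sampled uniformly, and run the algorithm with $\delta=1/(2m)$. Use coordinates in which $\mathcal E=\mathbb B$, and let $\gamma_\omega$ be the gauge of $X_\omega$. With probability at least $1-\zeta$, the functions $\hat g_\omega=\gamma_\omega-1$ define the same sets $X_\omega$, are $1$-Lipschitz, and satisfy
\[
\dist^2(y,X)\le m\kappa^2\,\E\,(\hat g_\omega^+(y))^2\qquad\text{for all }y\in\R^n.
\]
Thus $cM_g^2=\Ot(mn^2)$.
\end{corollary}

\begin{proof}
Since $\delta<1/m$, \eqref{eq:inner} gives $\mathbb B\subseteq X_\omega$ for every $\omega$. Hence every $\gamma_\omega$ is $1$-Lipschitz, and $\gamma=\max_\omega\gamma_\omega$ is the gauge of $X$. If $\gamma(y)>1$, then $y/\gamma(y)\in X\subseteq\kappa\mathbb B$. Therefore
\[
\dist(y,X)\le\|y\|\big(1-1/\gamma(y)\big)\le\kappa(\gamma(y)-1).
\]
Finally, $(\gamma(y)-1)^2\le\sum_\omega(\hat g_\omega^+(y))^2=m\,\E(\hat g_\omega^+(y))^2$.
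\end{proof}

The gauges can be evaluated by bisection along a ray. The change of variables does not depend on the objective, so one run serves any number of problems over $X$. It does, of course, alter the Lipschitz and strong convexity constants of each objective.

Second, the same algorithm learns the set of near-optimal solutions of $\min_{x\in X}f(x)$. Let $f:\R^n\to\R$ be convex and $M_f$-Lipschitz on $X$, with optimal value $f^*$ and minimizer $x^*$. Suppose we are given a level $t\ge f^*+\epsilon$, where $0<\epsilon\le2RM_f$. Contracting $X$ toward $x^*$ by the factor $\epsilon/(2RM_f)$ shows that $X\cap\{f\le t\}$ contains a ball of radius $r\epsilon/(2RM_f)$. Add the constraint $f\le t$ to every $X_\omega$. Theorem~\ref{thm:main} then yields an ellipsoid on which $f\le t$ and all but a fraction $\delta$ of the constraints hold. Its dilation by $\kappa$ contains every feasible point of value at most $t$. The accuracy $\epsilon$ enters only through $L$, and neither strong convexity nor linear regularity is needed.

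Finally, we state what the result does not give. Evaluating \eqref{eq:potential} involves maximizing convex quadratics over $P$, and we do not know how to implement Steps 1 and 2 in polynomial time. Whether ratio $\Ot(n)$ can be reached with $\Ot(n)$ calls \emph{and} polynomial computation remains open. Also, the minibatch here serves to reach violation probability $\delta$ without increasing the number of iterations; it does not bring that number below order $n$. We have not tried to optimize the constants or the powers of $L$.

\section{Conclusions}

We have determined, up to logarithmic factors, the information needed to round a convex set given by randomly observed functional constraints. The ratio of John's theorem is attained with a nearly linear number of cuts and about $n/\delta$ samples, and none of these quantities can be improved by a polynomial factor. The main tool is the perturbed L\"owner potential, which gains a constant from each cut even when the cut passes through a large Gaussian perturbation of the center.

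\end{document}
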